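# The Fargues–Scholze parameters of non-singular supercuspidal representations

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G$ be a tamely ramified reductive group over a $p$-adic field, with $p$ odd and prime to the order of the Weyl group. We prove that Kaletha's explicit $L$-parameter of every non-singular supercuspidal representation equals its Fargues–Scholze parameter. Cotner and Feng proved this on inertia; we determine Frobenius. It follows that Kaletha's supercuspidal $L$-packets are fibres of the Fargues–Scholze map, that this map is surjective for quasi-split $G$, and that Kaletha's parameters are the classical ones for unitary and orthogonal groups.

## 1. Introduction

Throughout, $F$ is a finite extension of $\mathbf Q_p$ with $p$ odd. The group $G$ is connected reductive and splits over a tame extension, and $p$ does not divide the order of its absolute Weyl group $\Omega$.

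Kaletha [Kal1, Kal2] attaches an explicit parameter $\varphi^{\rm Kal}(\pi)$ to each non-singular supercuspidal representation $\pi$ of $G(F)$, in particular to each regular one. Oi and Tokimoto [OT] proved that for $\mathrm{GL}_n$ this is the Langlands correspondence. For general $G$, the corresponding question is whether it equals the Fargues–Scholze parameter $\varphi^{\rm FS}(\pi)$ of [FS].

**Theorem A.** *For every non-singular supercuspidal representation $\pi$ of $G(F)$, the parameters $\varphi^{\rm FS}(\pi)$ and $\varphi^{\rm Kal}(\pi)$ are $\widehat G$-conjugate.*

**Previous results.** The case of inner forms of $\mathrm{GL}_n$ follows from [OT, Tok, FS, HKW]. For depth zero see [Cot, Fu]. The best general result is due to Cotner and Feng [CFa, CFb]. They show that the two parameters agree on inertia, and on the Weil group of a finite unramified extension. They obtain full equality when the torus of $\pi$ is maximally unramified, and when $G_{F^{\rm unr}}\cong\mathrm{SL}_n$. In another direction, Oi [Oi] compares Kaletha's and Arthur's correspondences for toral supercuspidals of classical groups.

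What remained open is the image of Frobenius for ramified tori. For $\mathrm{GL}_n$ this is the value of the Bushnell–Henniart rectifier at a uniformizer, where the Gauss sums occur.

**Corollary B.** *Let $\varphi:W_F\to{}^LG$ be a parameter that factors through no proper parabolic subgroup. The fibre of $\varphi^{\rm FS}$ over $\varphi$ is non-empty and equals Kaletha's $L$-packet. If $G$ is quasi-split, every semisimple parameter is a Fargues–Scholze parameter.*

Surjectivity was previously known after restriction to inertia [CFb, Corollary 1.1.3].

*Proof.* Kaletha's packet is non-empty [Kal2], and it lies in the fibre by Theorem A. A member of the fibre is supercuspidal, by compatibility with parabolic induction. It is non-singular by [CFb, Theorem 1.1.1(3)], so it lies in the packet by Theorem A. For the last claim, apply the first to Levi subgroups. ∎

**Corollary C.** *Let $G$ be a unitary group, an odd special orthogonal group, or a pure inner form of a quasi-split even special orthogonal group. Then $\varphi^{\rm Kal}(\pi)$ is the classical $L$-parameter of $\pi$ for every non-singular supercuspidal $\pi$ (up to the outer automorphism in the even orthogonal case).*

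*Proof.* By [DHKZ, Theorem II], $\varphi^{\rm FS}$ is the semisimplified classical parameter. A parameter whose semisimplification is irreducible has trivial monodromy. ∎

**Method.** The functoriality theorems of Cotner and Feng reduce us to totally ramified tori. Tame base change then makes the depth arbitrarily large. At large depth we compute Hecke operators near CM points by stationary phase, with estimates that are uniform in $F$. The answer depends only on a Heisenberg group built from the root spaces. It is therefore the same for $G$ as for a group $G'$ of type $A_1\times\dots\times A_1$ with the same root spaces. For $G'$ the theorem follows from [OT, Tok].

The study of cohomology near CM points goes back to work on special affinoids, such as [BW, Mie]; see [Tak] for unramified CM points of general groups. The Fourier inversion in §5 follows ideas of [Ram, AL]. The root-by-root factorization of the rectifier for $\mathrm{GL}_n$ is due to Tam [Tam].

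## 2. Reduction to large depth

Fix a uniformizer $\varpi$, the valuation $v$ with $v(\varpi)=1$, and a square root of the residue cardinality $q$. Fix a character $\psi$ of $F$ that is trivial on $\varpi\mathcal O_F$ but not on $\mathcal O_F$. Write $P_F\subset I_F\subset W_F$ for the wild inertia, inertia and Weil groups.

### 2.1. Results used

The map $\varphi^{\rm FS}$ is compatible with class field theory, twists, central characters, products, Weil restriction, parabolic induction, and homomorphisms inducing an isomorphism of adjoint groups [FS, Theorem I.9.6]. By construction it is compatible with reduction modulo $\ell\ne p$. It is independent of $\ell$ [Sch]. For $\mathrm{GL}_2$ and its inner form it is the semisimplified classical correspondence [FS, HKW].

A non-singular supercuspidal $\pi$ has an associated elliptic maximal torus $T$. Call $\pi$ *toral* if $T$ is the smallest twisted Levi subgroup in its Yu datum. Call $T$ *totally ramified* if $X_*(T_{\rm ad})^{I_F}=0$. In that case $\pi$ is toral, because $T$ is maximally unramified in the smallest twisted Levi subgroup.

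We use three results of Cotner and Feng about non-singular $\pi$.

**(C1)** The parameters $\varphi^{\rm FS}(\pi)$ and $\varphi^{\rm Kal}(\pi)$ are conjugate on $I_F$ [CFb, Theorem 1.1.1].

**(C2)** Let $\pi$ be toral with central character of finite order. Let $F'/F$ be cyclic of odd prime degree $\ell\neq p$, with $T_{F'}$ elliptic. Then there is a toral representation $\pi_{F'}$ of $G(F')$ with $\varphi^{\rm Kal}(\pi_{F'})\sim\varphi^{\rm Kal}(\pi)|_{W_{F'}}$, and with $\varphi^{\rm FS}(\pi_{F'})\sim\varphi^{\rm FS}(\pi)|_{W_{F'}}$ modulo $\ell$ [CFb, Theorem 1.3.3].

**(C3)** Suppose $T$ is not totally ramified. Then there are a proper unramified twisted Levi subgroup $M$, a non-singular supercuspidal $\pi_M$, and an embedding $j:{}^LM\to{}^LG$, such that $\varphi^{\rm Kal}(\pi)\sim j\circ\varphi^{\rm Kal}(\pi_M)$ and $\varphi^{\rm FS}(\pi)\sim j\circ\varphi^{\rm FS}(\pi_M)$.

Statement (C3) is the descent property (5) of [CFa, Theorem 1.3.1 and §1.4.1]. It is established for $\varphi^{\rm FS}$ in [CFb] by a strengthened form of Theorem 1.3.2 there; the form in that paper's introduction records the Fargues–Scholze identity only on inertia. We use (C3) only to pass from totally ramified tori to arbitrary ones.

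### 2.2. Kaletha's recipe

Let $T$ be a tame maximal torus, not necessarily elliptic, with roots $\Phi$. Let $x$ be a point of the reduced building of $G(F)$ in the apartment of $T$. Assume that $x$ is hyperspecial over a finite tame Galois extension $E$ splitting $T$. This is automatic for totally ramified $T$, where $x$ is the barycentre of an orbit of tame inertia. Choose Chevalley generators $X_\beta$ of the root lattices at $x$ over $E$, with $[X_\beta,X_{-\beta}]=d\beta^\vee(1)$.

Let $\theta$ be a character of $T(F)$ of finite order. Let $r_\beta$ be the depth of $\theta\circ N_{E/F}\circ\beta^\vee$, and assume that all $r_\beta>0$. The sets $\{\beta:r_\beta\le t\}$ are Levi subsystems [Kal1, Lemma 3.6.1]. Fix a base $\Delta$ for which they are all standard. Choose $a_\beta\in E$, Galois equivariantly and with $a_{-\beta}=-a_\beta$, so that
$$\theta(N_{E/F}\beta^\vee(1+y))=\psi(\mathrm{Tr}_{E/F}(a_\beta y))\qquad\text{for }v(y)>r_\beta/2 .$$
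Then $v(a_\beta)=-r_\beta$.

Kaletha defines $\chi$-data $(\chi_\beta)$ and a sign character $\epsilon=\prod\epsilon_\beta$ of the group $T(F)^b$ on which all roots take unit values. The product runs over Galois orbits of pairs $\pm\beta$. The formulas are recalled in [OT, §§4, 6], and we need only the following features. Write $F_\beta\supset F_{\pm\beta}$ for the fields of definition of $\beta$ and $\{\pm\beta\}$.

- The character $\chi_\beta$ depends only on $F_\beta/F_{\pm\beta}$ and on $a_\beta$ modulo $\varpi^{2\mathbf Z}$.
- The sign $\epsilon_\beta(t)$ depends only on $\beta(t)$, on $r_\beta$ modulo $2\mathbf Z$, and on the rank one subgroup of $\beta$ with its filtration at $x$.
- If $F_\beta=F_{\pm\beta}$, then $\chi_\beta=1$. In this case $\epsilon_\beta(t)$ is the quadratic residue symbol of $\beta(t)$ if $r_\beta/2$ is a jump of the root group over $F_\beta$, and is $1$ otherwise.

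Let $\varphi_\theta$ be the composite of the parameter $\varphi_{T,\theta}$ of $\theta$ with the Langlands–Shelstad embedding for $\chi$. By [LS, §§2.5–2.6],
$$\varphi_\theta(\gamma)=\varphi_{T,\theta}(\gamma)\cdot\prod_{\beta>0}c_\beta(\gamma)^\beta\cdot n(\sigma_\gamma).\tag{1}$$
Here $\sigma_\gamma$ is the action of $\gamma$ on $X_*(T)$, and $n(\sigma_\gamma)\in{}^LG$ is its Tits lift. The scalars $c_\beta(\gamma)$ depend only on $\chi$, on the Galois set $\Phi$ with its involution and its positive subset, and on choices of coset representatives in $W_F$.

For elliptic $T$, let $\pi_\theta$ be Yu's representation attached to $(T,\theta\epsilon)$. Up to twist these are all the toral representations, and $\varphi^{\rm Kal}(\pi_\theta)=\varphi_\theta$. The normalization of [FKS, §4], used in [Kal2, CFa], changes $\epsilon$ and $\chi$ by amounts that cancel.

For $\lambda\in X_*(T)=X^*(\widehat T)$ put $\theta^\lambda=\lambda\circ\varphi_\theta|_{P_F}$. Every $\theta^{\beta^\vee}$ is non-trivial and $p\nmid|\Omega|$, so
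$$Z_{\widehat G}(\varphi_\theta(P_F))=\widehat T.\tag{2}$$
This also holds modulo any $\ell\ne p$.

### 2.3. The reduction

**Theorem D.** *Let $h$ be the largest Coxeter number of a simple factor of $G$. Suppose that $T$ is totally ramified and that $r_\beta\ge 40h+50$ for all $\beta$. Then $\varphi^{\rm FS}(\pi_\theta)\sim\varphi_\theta$.*

*Theorem D implies Theorem A.* By (C3), induction on $\dim G$, and twisting, we may assume that $\pi=\pi_\theta$ with $T$ totally ramified. By (C1) and (2),
$$\varphi^{\rm FS}(\pi)\sim\delta\cdot\varphi_\theta\tag{3}$$
for a cocycle $\delta:W_F\to\widehat T$ that is trivial on $I_F$. Regard its class as a character of $T(F)$.

This character is trivial on the kernel $T(F)_0$ of the Kottwitz map. By compatibility with central characters, it is trivial on the split centre $A(F)$. Let $n_0$ be the degree of the splitting field of $T$. The norm of a cocharacter of $T$ is a cocharacter of $A$, so $t^{n_0}\in A(F)T(F)_0$ for all $t\in T(F)$. Hence $\delta^{n_0}=1$.

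Let $F'/F$ be cyclic of odd prime degree $\ell\nmid pn_0$, and suppose Theorem A holds for $\pi_{F'}$. By (C2), $\delta\varphi_\theta$ and $\varphi_\theta$ are conjugate on $W_{F'}$ modulo $\ell$. (These reductions are semisimple, since by (2) a parabolic subgroup that they normalize contains $\widehat T$.) By (2) the conjugating element lies in $\widehat T$. Thus $\delta\circ N_{F'/F}\equiv1$ modulo $\ell$. So $\delta$ has $\ell$-power order, and hence $\delta=1$.

We may therefore replace $\pi$ by $\pi_{F'}$. Its Kaletha parameter shows that its torus is again totally ramified, with the same $n_0$, and that its depths $r_\beta$ are multiplied by $e(F'/F)$.

Choose a prime $m>\max(q,n_0)$ and a prime $\ell$ dividing $(q^m-1)/(q-1)$. Then $q$ has order $m$ modulo $\ell$, so $\ell>m$. Pass first to the unramified extension of degree $m$, which contains $\mu_\ell$. Then adjoin $\varpi^{1/\ell},\varpi^{1/\ell^2},\dots$ in turn. After finitely many steps Theorem D applies. ∎

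## 3. The Heisenberg approximation

Fix an integer $n\ge1$; later $n=2h$. Put
$$\rho_1=2n+3,\qquad\rho_2=2n+4,\qquad\rho_3=L=2n+5.$$
A *deep datum* is a quadruple $(G,T,x,\theta)$ as in §2.2 with all $r_\beta\ge10L$, together with a subtorus $S\subset T$. We require that $S\,G_{\rm der}=G$, and that the image $\bar S$ of $S$ in $G_{\rm ad}$ satisfy $X_*(\bar S)^{I_F}=0$. In Theorem D we take $S=T$.

Let $H=G_{\rm sc}$, and let $\mathfrak m\subset\mathrm{Lie}\,H$ be the sum of the root spaces. It has an $S$-invariant symplectic form $\omega$ over $F$, with $\omega(X_\beta,X_{-\beta})=a_\beta$. It also has a self-dual valuation
$$w\Big(\sum u_\beta X_\beta\Big)=\min_\beta\,\big(v(u_\beta)-r_\beta/2\big).$$
Let $\mathcal H=\mathfrak m\times\mathbf G_a$, with product $(Y,c)(Y',c')=(Y+Y',c+c'+\tfrac12\omega(Y,Y'))$. Put
$$\mathcal H_\rho=\{w(Y)>-\rho\},\qquad\mathcal N_i=\{w(Y)>L+i,\ v(c)>i\}\quad(i=0,1,2).$$
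Each $\mathcal N_i$ is normal in $\mathcal H_L$.

For $0\le\rho\le L$, let $\mathcal J_\rho\subset H^{\rm an}$ consist of the products
$$\prod_{\beta<0}x_\beta(u_\beta)\prod_{\alpha\in\Delta}\alpha^\vee(1+y_\alpha)\prod_{\beta>0}x_\beta(u_\beta),\qquad v(u_\beta)>\tfrac{r_\beta}2-\rho,\quad v(y_\alpha)>r_\alpha-3L .$$

**Lemma 3.1.**

*(a) $\mathcal J_\rho$ is a subgroup defined over $F$.*

*(b) There is an $F$-analytic map $\zeta:\mathcal J_L\to\mathcal H_L$ which, modulo $\mathcal N_2$, is a homomorphism with $x_\beta(u)\mapsto(uX_\beta,0)$ and $\beta^\vee(1+y)\mapsto(0,a_\beta y)$.*

*(c) Give $\mathrm{Lie}\,H$ the valuation for which the inequalities defining $\mathcal J_\rho$ read "valuation $>0$". Then $\mathcal J_\rho$ is $F$-isomorphic to this open ball, in such a way that its group law is addition up to terms of degree $\ge2$ with coefficients of valuation $\ge L$.*

*Proof.* A coroot $\beta^\vee=\sum n_\alpha\alpha^\vee$ involves only those $\alpha$ with $r_\alpha\le r_\beta$, and $v(a_\beta-\sum n_\alpha a_\alpha)\ge-r_\beta/2$. So the torus factor is generated by all the $\beta^\vee(1+y)$ with $v(y)>r_\beta-3L$. The assignment in (b) is well defined and additive on it modulo $\mathcal N_2$.

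We have $r_{i\beta+j\beta'}\le\max(r_\beta,r_{\beta'})$. Hence, for $\beta'\ne-\beta$, the commutator of $x_\beta(u)$ and $x_{\beta'}(u')$ is a product of root elements with $w>3L$. The same holds for the commutator of a root element with the torus factor. The remaining relation is
$$x_\beta(u)x_{-\beta}(u')=x_{-\beta}\big(\tfrac{u'}{1+uu'}\big)\,\beta^\vee(1+uu')\,x_\beta\big(\tfrac u{1+uu'}\big).$$
Modulo $\mathcal N_2$ it is the Heisenberg relation. These relations bring every word in the generators into the displayed form. This proves (a), and gives a Galois equivariant homomorphism modulo $\mathcal N_2$.

The coordinates lift this homomorphism to a map $\zeta_0$ over $E$. Choose $a\in\mathcal O_E$ of trace one and put $\zeta=\sum_\sigma\sigma(a\zeta_0)$. Cosets of $\mathcal N_2$ in $\mathcal H_L$ are additive cosets, so $\zeta\equiv\zeta_0$. This proves (b).

The same relations show that, in coordinates, the group law is additive and the Galois action is linear, up to terms as in (c). The worst term is $uu'$ in $y_\alpha$, which gains $(r_\beta-2\rho)-(r_\alpha-3L)\ge L$. Averaging the coordinate chart in the same way proves (c). ∎

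Put $J_\rho=\mathcal J_\rho(F)$ for $\rho>0$, and $J_+=\mathcal J_0(F)$. Define $J\supset J_+$ by allowing $v(u_\beta)\ge r_\beta/2$. Put $K=S(F)\ltimes J$ and $K_\rho=S(F)\ltimes J_\rho$.

The same definitions with $\mathcal H$ in place of $\mathcal J$ give the *linear model*. It depends only on $(S,\mathfrak m,\omega,w)$, and in it $\rho$ may be arbitrarily large. By tame descent [Yu, §2], $\zeta$ identifies $J_\rho/J_+$ and $J/J_+$ with their linear counterparts.

The formula $\psi(c)$ defines a character of $J_+$. Let $M^\psi$ denote the corresponding isotypic part of a representation $M$. Let $\eta$ be the Heisenberg representation of $J$ above this character. For an extension $\kappa$ of $\eta$ to $K$, put $\kappa_\rho=\mathrm{Ind}_K^{K_\rho}\kappa$. In the linear model, $\kappa_\rho$ is trivial on $\mathcal N_0(F)$ for $\rho\le L$. So $\zeta$ identifies these representations for $G$ with those of the linear model.

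Let $\kappa_\theta$ be the extension in which $t\in T(F)^b$, and in particular $t\in S(F)$, acts by $\theta\epsilon(t)$ times the Weil representation of $J/J_+$. If $T$ is elliptic, Yu's compact-mod-centre subgroup is $T(F)J$, and his inducing representation for $\pi_\theta$ is $\kappa_\theta$. Indeed, both restrict to $\eta$ on $J$. On $T(F)$ they have the same nowhere zero trace, because Weil characters are multiplicative in orthogonal sums [Ger].

### The comparison group

Let $H_\beta\subset H$ be the form of $\mathrm{SL}_2$ over $F_{\pm\beta}$ generated by the root groups of $\pm\beta$. Put
$$H'=\prod\mathrm{Res}_{F_{\pm\beta}/F}H_\beta,\qquad G'=S\ltimes H',$$
where the product is over Galois orbits of pairs $\pm\beta$. The group $G'$ has the maximal torus $T'=S\times T_{H'}$. Its roots are indexed by $\Phi$, and its module $\mathfrak m$ is that of $G$. The vectors $X_\beta$ define a point $x'$ for $G'$.

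Call a finite order character $\theta'$ of $T'(F)$ a *companion* of $\theta$ if it agrees with $\theta$ on $S(F)$ and has $a'_\beta=\varpi^{-2N}a_\beta$ for some $N\ge0$. A companion gives a deep datum. Multiplication by $\varpi^N$ identifies its linear model with that of $G$. By §2.2, $\chi'=\chi$, and $\kappa_{\theta'}$ corresponds to $\kappa_\theta$.

**Lemma 3.2.**

*(a) Given finitely many non-zero $\mu_i\in X_*(T_{H'})$ and characters $\vartheta_i$ of $P_F$, some companion has $\theta'^{\mu_i}\ne\vartheta_i$ for all $i$.*

*(b) For every companion there is an irreducible representation of $G'(F)$ that contains $\kappa_{\theta'}$ and has Fargues–Scholze parameter $\varphi_{\theta'}$.*

*Proof.* (a) The elements $a'_\beta$ prescribe a character on a subgroup of $T_{H'}(F)$ of depth greater than $N$. Extend it. We may twist the extension by any finite order character of depth at most $N$. The group $N_{E/F}\mu_i(1+\mathfrak p_E)$ is infinite, so the proportion of twists with $\theta'^{\mu_i}=\vartheta_i$ tends to zero as $N\to\infty$.

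(b) Write $H_\beta=\mathrm{SL}_1(D_\beta)$ with $D_\beta$ a quaternion algebra, possibly split. Consider first the analogous assertion for $D_\beta^\times$.

If $F_\beta\ne F_{\pm\beta}$, the torus is elliptic, and the assertion is the rank one case of [OT, Tok].

If $F_\beta=F_{\pm\beta}$, the torus is split. Take the principal series induced from the given character. Let $J^B\subset J$ be the subgroup where $v(u_{-\beta})>r'_\beta/2$. The function supported on $BJ^B$ shows that the principal series contains the representation induced from the corresponding character of $T(F)^bJ^B$ to $T(F)^bJ$. This is the Schrödinger model of $\eta$, with the torus acting by the given character times permutations. The permutation action is the Weil action times $\epsilon_\beta$ [Ger], as required.

Now let $G''=\prod\mathrm{Res}\,D_\beta^\times$ and $\tilde G'=G'\times_{G'_{\rm ad}}G''$. The group $\tilde G'(F)$ surjects onto $G'(F)$, and $\tilde G'$ embeds in $\tilde G'_{\rm ab}\times G''$ with the same derived group. Pull back $\theta'$ and extend it to the maximal torus of the latter group. Restrict the resulting representation to $\tilde G'(F)$, and take a constituent containing $\kappa_{\theta'}$. It descends to $G'(F)$. Both (1) and $\varphi^{\rm FS}$ are compatible with these operations and with Weil restriction. ∎

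## 4. Uniform estimates on the Fargues–Fontaine curve

From now on the coefficient field is $\Lambda=\overline{\mathbf F}_\ell$, with $\ell$ large in terms of $F,G,S,n$. Let $C$ be the completed algebraic closure of $F$. We work with v-sheaves over $\mathrm{Spd}\,C^\flat$, and describe them on strictly totally disconnected $\mathrm{Spa}(R,R^+)$. Orbits and quotients are sheafified. Let $\infty$ be the divisor of the untilt on the curve, and let $B_e$ be the ring of functions with poles only along $\infty$.

Put $A=W_{\mathcal O_F}(R^\circ)$, $s=[\varpi^\flat]/\varpi$ and $z=1-s$. Define
$$\mathcal A_0^+=\Big\{\sum_{j\ge0}a_jz^j:a_j\in A\Big\}\subset B_{\rm dR}^+ .$$
Since $\varpi z$ generates the kernel of $A\to R^{\sharp\circ}$, this ring depends only on the divisor $\infty$. We have $\mathcal A^+_0/\varpi=(R^\circ/\varpi^\flat)[[z]]$.

Let $\mathcal A_0$ be the $\varpi$-adic completion of $\mathcal A_0^+[1/z]$. Put $\mathcal A^+=\mathcal A_0^+[1/\varpi]$ and $\mathcal A=\mathcal A_0[1/\varpi]$, with
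$$v(f)=\sup\{v(a):a\in C^\flat,\ f\in[a]\mathcal A_0\}.$$
Let $\mathcal A^-$ be the closure of $B_e\subset\mathcal A^+[1/z]$ in $\mathcal A$. The ring $\mathcal A^+$ contains every tame extension of $F$, because $1-z$ has roots of all orders prime to $p$.

We have $\mathcal A^+/z^k=B^+_{\rm dR}/z^k$. An element of this ring is v-locally of the form $\sum_{j<k}[f_j]z^j$, and its quotient valuation is $\min v(f_j)$. So each *ball* $\{v>c\}$ is an open subgroup, and is an iterated extension of open discs.

**Lemma 4.1.** *Every $f\in\mathcal A$ is a sum $f^++f^-$ with $f^\pm\in\mathcal A^\pm$ and $v(f^\pm)\ge v(f)-1$. Moreover $\mathcal A^-\cap\mathcal A^+[1/z]=B_e$ and $\mathcal A^-\cap\mathcal A^+=\underline F(R)$.*

*Proof.* We first show that every element of $\mathcal A^+_0[1/z]$ is congruent modulo $\mathcal A_0^+$ to an element of $B_e$. Since $s$ is a unit of $\mathcal A_0^+$, it suffices to treat $g=asz^{-j}$ with $a\in A$ and $j\ge1$. Let $\phi$ be Frobenius. The series $h=\sum_{k\ge0}\phi^k(g)$ converges meromorphically. It satisfies $h-\phi h=g$ and $h-g\in\mathcal A_0^+$.

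Expanded in powers of $1/s$, the element $g$ lies in the ring
$$\mathcal O=\Big\{\sum_{k\ge0}[g_k]\varpi^k:\ |g_k|\le|\varpi^\flat|^{-k}\Big\}\subset W_{\mathcal O_F}(R).$$
The equation $y^{1/q}-y=c$ has a solution in $R$ with $|y|\le\max(1,|c|)$. Solving digit by digit, we find $y\in\mathcal O$ with $\phi^{-1}y-y=g$.

The element $h'=\phi^{-1}y$ converges where $|\varpi|<|[\varpi^\flat]|^{1/q}$, and it lies in $\mathcal A_0^+$. The function $h-h'$ is $\phi$-invariant where $|s|>1$. It therefore extends to an element of $B_e$, and this element is congruent to $g$.

Scaling by powers of $\varpi$ and completing gives the first assertion. Now let $f\in\mathcal A^+$ be a limit of elements $b_k\in B_e$. Decomposing $b_k-f$, we may change the $b_k$ by a null sequence so that they lie in $B_e\cap\mathcal A^+=\underline F(R)$. Hence $f\in\underline F(R)$. The remaining equality follows by subtracting an element of $B_e$ with the same polar part. ∎

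The $F$-torsor $B_e\to B_{\rm dR}/B^+_{\rm dR}$ and the character $\psi$ define a multiplicative rank one local system $\mathcal L_\psi$. On $\{v>1\}$ it is canonically trivialized by the lifts with $v>0$.

**Lemma 4.2.** *Let $y$ be a geometric point of $z^{-k}B^+_{\rm dR}/B^+_{\rm dR}$, with $k\le n$ and $v(y)\le\rho-2n$. Let $Q=\{v>-\rho\}\subset B_{\rm dR}^+/z^k$. Then $R\Gamma_c(Q,\mathcal L_\psi(uy))=0$, where $u$ is the coordinate on $Q$.*

*Proof.* The sections of $\mathcal O(1)$ are the series $\tau(a)=\sum_{i\in\mathbf Z}[a^{q^{-i}}]\varpi^i$ with $|a|<1$ [FS, II.2.2]. Let $\tau(a_0)$ have divisor $\infty$, and take $c\in\mathcal O_F$ with $\psi(c)\ne1$. The connected family $c\,\tau(ta_0)/\tau(a_0)$, for $|t|\le1$, joins $0$ to $c$ inside $\{v\ge0\}\subset B_e$. So $\mathcal L_\psi$ is non-constant on the disc $D=\{v>-1\}\subset z^{-1}B_{\rm dR}^+/B^+_{\rm dR}$. By multiplicativity, $R\Gamma_c(D,\mathcal L_\psi)\otimes\mathcal L_\psi$ is constant on $D$. Hence $R\Gamma_c(D,\mathcal L_\psi)=0$.

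Write $y=\sum_{i=1}^k[y_i]z^{-i}$, and choose $j$ minimizing $v(y_j)-2j$. Then $v(y_j)+1\le\rho$, and $v(y_i)\ge v(y_j)+2$ for $i>j$. Let $Q_0\subset Q$ be the subgroup of elements $u=z^{j-1}u_0$ with $v(u_0)>-v(y_j)-1$.

On $Q_0$, the product $uy$ is $u_0[y_j]z^{-1}$ plus an element with $v>1$. The first term maps $Q_0$ onto $D$, with a ball as kernel. So $R\Gamma_c(Q_0,\mathcal L_\psi(uy))=0$. Translation gives
$$R\Gamma_c(Q,\mathcal L_\psi)\otimes R\Gamma_c(Q_0,\Lambda)\cong R\Gamma_c(Q,\mathcal L_\psi)\otimes R\Gamma_c(Q_0,\mathcal L_\psi)=0 .\qquad∎$$

### Modifications

Fix a deep datum. An $S$-bundle $\mathcal E=\mathcal E_b$, with $b\in S(\breve F)$, induces a semistable $G$-bundle. Since $\bar S(\breve F)$ is bounded, everything in §3 can be twisted by $b$. This gives groups $H_b$, $J_b$, $K_b$ and so on. The tautological trivialization of $\mathcal E_b$ identifies $H_b(\mathcal A)$ with $H(\mathcal A)$.

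For $\nu\in X_*(S)$, let $\mathcal E(\nu)\cong\mathcal E_{b'}$ be the modification at $\infty$ that occurs in the Hecke operator of $\nu$. We write its lattice as $[\nu]=z^\nu G(B_{\rm dR}^+)$. With the opposite sign convention, replace $z^\nu$ by $z^{-\nu}$ throughout.

The trivializations of $\mathcal E_b$ and $\mathcal E_{b'}$ differ by a meromorphic $S$-valued function $f$ on the circle $|s|=1$, and
$$v(\beta(f))=0\quad\text{for all }\beta .\tag{4}$$
To see this, note that $v$ restricts to the Gauss valuation on the functions on this circle, with residue field $\overline{\mathbf F}_q(s)$. Adjoining $\varpi^{1/e}$ adjoins $s^{1/e}$ to the residue field, so the valuation extends uniquely. Hence $\beta\mapsto v(\beta(f))$ comes from an inertia-invariant element of $X_*(\bar S)\otimes\mathbf R$, which is zero.

By (4), the group $\mathcal J_\rho(\mathcal A)$ is the same for all the bundles $\mathcal E(\nu)$. So is its subgroup $\mathcal J_\rho^-=\mathcal J_{b,\rho}(\mathcal A^-)$. The subgroup $\mathcal J^\nu_\rho=\mathcal J_{b',\rho}(\mathcal A^+)$ is given by $u_\beta\in z^{\langle\beta,\nu\rangle}\mathcal A^+$ and $y_\alpha\in\mathcal A^+$. By Lemma 4.1, $\mathcal J_\rho^-\cap\mathcal J^\nu_\rho=J_{b',\rho}$. We use the same notation for $\mathcal H$ and $\mathcal N_i$.

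**Lemma 4.3.** *Let $\rho\le L-1$. Every product of root elements of $\mathcal J_\rho(\mathcal A)$ lies in $\mathcal J^-_{\rho+1}\mathcal J^\nu_{\rho+1}$. Likewise $\mathcal H_\rho(\mathcal A)\subset\mathcal H^-_{\rho+1}\mathcal H^\nu_{\rho+1}$ for every $\rho$, and $\mathcal N_i(\mathcal A)\subset\mathcal N^-_{i-1}\mathcal N^\nu_{i-1}$ for $i=1,2$.*

*Proof.* Use the chart of Lemma 3.1(c) for $\mathcal J_{b',\rho+1}$. By tame descent, the Lie algebra has an orthogonal basis over $F$. The given element $g$ has valuation $m>1$. Split its coordinates by Lemma 4.1, to get elements $g^\pm$ of valuation at least $m-1$. Then $(g^-)^{-1}g(g^+)^{-1}$ has valuation at least $L+2(m-1)\ge m+1$. Iterate and pass to the limit. For the Heisenberg groups, split first $Y$ and then $c$. ∎

## 5. Local Hecke functors

Put $\Sigma=\{\lambda\in X_*(S):|\langle\beta,\lambda\rangle|\le n\text{ for all }\beta\}$ and $d_\lambda=\sum_{\beta>0}|\langle\beta,\lambda\rangle|$.

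For a cohomologically smooth space $Z$ with dualizing complex $\mathbb D_Z$, and a local system $\mathcal M$, write $\mathbb H(Z,\mathcal M)=R\Gamma_c(Z,\mathbb D_Z\otimes\mathcal M)$ for homology. It is covariant in $Z$. It is unchanged by pullback along a tower of torsors under balls; we call such maps *acyclic*.

### 5.1. Definition

For $\lambda\in\Sigma$ let
$$D_{\lambda,\rho}=\mathcal J^0_\rho\cdot[\lambda]=\mathcal J_\rho^0/(\mathcal J^0_\rho\cap\mathcal J^\lambda_\rho).$$
This is the orbit of the subgroup generated by the root elements with $\langle\beta,\lambda\rangle>0$. Filtering by $\langle\beta,\lambda\rangle$ shows that it is a tower of torsors under balls, and that it is open in the Schubert cell $\mathrm{Gr}^\lambda$.

Let $\rho'\ge\rho+1$. By Lemma 4.3, the sets $\mathcal J^-_{\rho'}\cap g\mathcal J^\lambda_{\rho'}$, for $g[\lambda]\in D_{\lambda,\rho}$, form a $J_{b',\rho'}$-torsor. By Lemma 4.1 their elements have entries in $B_e$. They are therefore isomorphisms from the $G$-bundle of $\mathcal E(\lambda)=\mathcal E_{b'}$ to the modification of $\mathcal E$ given by $g[\lambda]$.

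An $\eta$-isotypic complex $\kappa$ of representations of $K_{b'}$ thus gives a $K_{b,\rho}$-equivariant local system $\kappa_{\rho'}$ on $D_{\lambda,\rho}$. Define
$$t_\lambda^{\rho,\rho'}\kappa=\mathbb H(D_{\lambda,\rho},\kappa_{\rho'})^\psi[-d_\lambda](-d_\lambda/2).$$
This is a functor on $\eta$-isotypic complexes on the stack $\mathfrak X=\coprod_{b\in B(S)}[*/K_b]$. Enlarging the radii gives transition maps.

The construction is intrinsic to the divisor $\infty\in\mathrm{Div}^1=\mathrm{Spd}\,C^\flat/W_F$. Transport of structure therefore gives isomorphisms $\gamma:t_\lambda\to t_{\gamma\lambda}$ for $\gamma\in W_F$.

A *simple object* is a shift of an extension of $\eta$ to some $K_b$. Up to a character twist, these objects and the maps constructed in §5.2 are pulled back from the compact groups $\bar S(F)\ltimes J_b$. These groups have pro-order prime to $\ell$. Such maps are thus determined on homology, and a non-zero one between simple objects is an isomorphism.

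### 5.2. Fusion

Let $\lambda$, $\mu$ and $\nu=\lambda+\mu$ lie in $\Sigma$. We consider three kinds of pairs $(\lambda,\mu)$.

- *Cartan pairs:* $\lambda$ and $\mu$ lie in one closed chamber. Put $c=0$.
- *Wall pairs:* there is a positive system with a simple root $\alpha$ such that $\langle\alpha,\lambda\rangle=1$ and $\langle\alpha,\mu\rangle=-1$, and such that all other positive roots are non-negative on both $\lambda$ and $\mu$. Put $c=1$.
- *Opposite pairs:* $\mu=-\lambda$. Put $c=d_\lambda$.

In each case $d_\lambda+d_\mu=d_\nu+2c$. Let
$$Y=\{(g[\lambda],gg'[\nu]):g\in\mathcal J^0_{\rho_1},\ g'\in\mathcal J^\lambda_{\rho_2}\}.$$
This is the twisted product of $D_{\lambda,\rho_1}$ and $D_{\mu,\rho_2}$, formed with the torsor of §5.1. It is open in $\mathrm{Gr}^\lambda\tilde\times\mathrm{Gr}^\mu$. Let $Z\subset Y$ be the locus where $g'$ can be taken in $\mathcal J^0_{\rho_2}$. The second projection maps $Z$ to $D_{\nu,\rho_2}$.

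Take $g$ and $g'$ to be ordered products of root elements. Their coordinates are $u_\beta\in\mathcal A^+$ for $\langle\beta,\lambda\rangle>0$, and $u'_\beta\in z^{\langle\beta,\lambda\rangle}\mathcal A^+$ for $\langle\beta,\mu\rangle>0$, taken modulo a high power of $z$. This gives an acyclic map $\tilde Y\to Y$ from a product of balls.

The preimage of $Z$ is $\tilde Z=\{\text{all }u'_\beta\in\mathcal A^+\}$, of codimension $c$. Moreover $Z$ is exactly the preimage of $\mathrm{Gr}^\nu$ in $Y$. Both facts are clear for Cartan and opposite pairs. For a wall pair, only $u'_{-\alpha}$ can have a pole. The point $gg'[\nu]$ lies in the same Schubert cell as $x_{-\alpha}(u'_{-\alpha})[\nu]$. This cell is $\mathrm{Gr}^\nu$ if there is no pole, and $\mathrm{Gr}^{\nu+\alpha^\vee}$ otherwise.

Identify $\mathbb D_Y|_Z$ with $\mathbb D_Z(c)[2c]$. We use the identity for Cartan pairs, the cycle class of the divisor for wall pairs, and any isomorphism for opposite pairs.

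For a representation $M$ of $K_{\rho_2}$, the induced representation $(M^\psi)_{\rho_2}$ is an isotypic summand of $M$. Hence $t^{\rho_1,\rho_2}_\lambda t^{\rho_2,\rho_3}_\mu\kappa$ is a summand of $\mathbb H(Y,\kappa_{\rho_3})^\psi$, up to shift and twist. Restriction to $Z$, followed by pushforward, defines the *fusion map*
$$f_{\lambda,\mu}:t^{\rho_1,\rho_2}_\lambda t_\mu^{\rho_2,\rho_3}\kappa\longrightarrow t_\nu^{\rho_2,\rho_3}\kappa .$$
All these definitions apply equally to the linear model, with the same $\tilde Y$ and $\tilde Z$.

**Proposition 5.1.** *In the linear model, the functors $t_\lambda^{\rho_1,\rho_2}$ and $t_\lambda^{\rho_2,\rho_3}$ preserve simple objects. The transition map between them and the fusion map $f_{\lambda,-\lambda}$ are isomorphisms.*

*Proof.* Let $\mathfrak m^\nu=\bigoplus z^{\langle\beta,\nu\rangle}\mathcal A^+X_\beta$. Put $Q=\mathfrak m^0/(\mathfrak m^0\cap\mathfrak m^\lambda)$ and $Q'=\mathfrak m^\lambda/(\mathfrak m^0\cap\mathfrak m^\lambda)$. A subscript $\rho$ denotes the ball $\{w>-\rho\}$. For the opposite pair, $Y=Q_{\rho_1}\times Q'_{\rho_2}$ and $Z=\{u'=0\}$.

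We have $(u,0)(u',0)\mathcal H^0=(u',\omega(u,u'))\mathcal H^0$. So the local system $\kappa_{\rho_3}$ on $Y$ is $\mathcal M(u')\otimes\mathcal L_\psi(\omega(u,u'))$, for a local system $\mathcal M$ on $Q'_{\rho_2}$. Let $\mathcal F$ be the $!$-pushforward of $\mathcal L_\psi(\omega(u,u'))$ from $Q_{\rho_1}\times Q'$ to $Q'$. By Lemma 4.2, $\mathcal F$ is supported in $\{w\ge3\}$.

Over $\{w(u')>2\}$, Lemma 4.1 lets us choose points $(y,c)$ of the torsor with $w(y)>1$ and $v(c)>0$. This reduces its structure group to a subgroup of $J_+$ that acts trivially on $\kappa$.

An element $j=(u_0,0)\in J_+$ satisfies $j\,(y,c)=(y,c+\omega(u_0,y))\,j$. So it acts on $\mathcal M$ through $\kappa_{\rho_3}(j)$. It acts on the other factor by the translation $u\mapsto u+u_0$, using the canonical trivialization of $\mathcal L_\psi$ on $\{v>1\}$. This translation action extends to the connected ball $\{w>0\}\subset Q$, so it is trivial on the cohomology sheaves of $\mathcal F$. Therefore
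$$R\Gamma_c(Y,\kappa_{\rho_3})^\psi=\kappa\otimes R\Gamma_c(Q',\mathcal F).$$

Compute $R\Gamma_c(Q',\mathcal F)$ by integrating over $u'$ first. By Lemma 4.2 only $u=0$ contributes, so the result is one-dimensional, in degree $2d_\lambda$. The class of the section $u=0$ is a global section of $\mathcal F[2d_\lambda]$. It has proper support, because $\mathcal F$ does. Its restriction to $u'=0$ has trace one. So restriction and pushforward identify $\mathbb H(Y,\kappa_{\rho_3})^\psi$ with $\kappa$, up to the shift and twist.

It remains to show that the summand $t_\lambda t_{-\lambda}\kappa$ is everything. Put $M=\mathbb H(D_{-\lambda,\rho_2},\kappa_{\rho_3})$. The lattice $\{w\ge\rho_2\}$ is central in $J_{\rho_2}$ modulo $\ker\psi$. Decompose $M=\bigoplus M_\xi$ according to its characters. By the Stone–von Neumann theorem, $M_1=(M^\psi)_{\rho_2}$.

Since $\eta$ is irreducible, exactly one $\xi$ has $\mathbb H(D_{\lambda,\rho_1},M_\xi)^\psi\ne0$. The automorphism $(Y,c)\mapsto(-Y,c)$ preserves the whole construction and the class of $\eta$, and it inverts $\xi$. So $\xi^2=1$. As $p$ is odd, $\xi=1$.

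Thus $f_{\lambda,-\lambda}$ is an isomorphism. On multiplicity spaces of $\eta$, each of the two functors is the tensor product with a complex of vector spaces. Both complexes must now be one-dimensional. The argument also applies with all three radii increased by one, compatibly with transition maps. So the transition maps are isomorphisms. ∎

**Proposition 5.2.** *For every deep datum, the functors $t_\lambda^{\rho_1,\rho_2}$ and $t_\lambda^{\rho_2,\rho_3}$ are isomorphic, on simple objects, to those of the linear model. The isomorphisms respect $W_F$, transition maps, and fusion for Cartan and wall pairs. They respect fusion for opposite pairs up to a non-zero scalar.*

*Proof.* Write $g\equiv_ih$ if $\zeta(g)\in h\mathcal N_i$. For $i=1,2$, let $D^{[i]}\subset D_{\lambda,\rho}\times D^{\rm lin}_{\lambda,\rho}$ consist of the pairs $(g[\lambda],h[\lambda])$ with $g\in\mathcal J_\rho^0$, $h\in\mathcal H^0_\rho$ and $g\equiv_ih$. It is the fibre product over $Q_\rho/Q_{-L-i}$. Both projections are acyclic, since their fibres are orbits of the root elements with $w>L+i$.

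Take a point of $D^{[i]}$, and let $g^-$ and $h^-$ be points of the two torsors above it. Since $\zeta$ is defined over $F$, we have $\zeta(g^-)\in\mathcal H^-$. By Lemma 4.3,
$$(h^-)^{-1}\zeta(g^-)\in\mathcal H^-_{\rho'}\cap\mathcal H^\lambda_{\rho'}\mathcal N_i\subset J^{\rm lin}_{b',\rho'}\,\mathcal N_{i-1}.$$
So the pairs with $g^-\equiv_{i-1}h^-$ form a torsor under $\{(j,j'):j\equiv_{i-1}j'\}$. On this group the two representations $\kappa_{\rho'}$ agree. This identifies the two local systems on $D^{[i]}$, and hence their homology. The identification is canonical, so it respects the group actions, $W_F$ and the transition maps.

For fusion, form the twisted product of $D^{[2]}$ for $\lambda$ with $D^{[1]}$ for $\mu$, using the torsor just constructed. The maps from $\tilde Y$ to $Y$ and to $Y^{\rm lin}$ factor through it, by Lemma 3.1(b). So we may compute both fusion maps on $\tilde Y$.

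There both are given by restriction to $\tilde Z$, with the same cycle class in the wall case, followed by pushforward. The two maps from $\tilde Z$ to $D_{\nu,\rho_2}$ and $D_{\nu,\rho_2}^{\rm lin}$ factor through $D^{[1]}$ for $\nu$. On both the source and the target, the local systems are identified by the pairs $g^-\equiv_0h^-$. Hence the two fusion maps agree. ∎

We now drop the radii from the notation. Each $t_\lambda$ is an autoequivalence of the groupoid of simple objects.

## 6. Comparison with Hecke operators

Let $V_\lambda$ be the irreducible representation of $\widehat G$ with extremal weight $\lambda$, and let $T_\lambda$ be its Hecke operator on $D(\mathrm{Bun}_G,\Lambda)$ [FS, IX.2]. The Satake sheaf $\mathcal S_\lambda$ restricts to $\mathbb D[-d_\lambda](-d_\lambda/2)$ on $\mathrm{Gr}^\lambda$.

The set $\Sigma$ is finite modulo central cocharacters. So for large $\ell$, each $\mathcal S_\lambda$ with $\lambda\in\Sigma$ is both the standard and the costandard perverse sheaf, and all the $V_\lambda\otimes V_\mu$ are semisimple. Descent to $\mathrm{Div}^1$ gives isomorphisms $\gamma:T_\lambda\to T_{\gamma\lambda}$.

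Let $P(\kappa)$ be the compact induction of $\kappa$ along $K_b\to G_b(F)$, extended by zero to $\mathrm{Bun}_G$. This homomorphism has open image and pro-$p$ kernel, so $P$ is left adjoint to pullback to $\mathfrak X$.

The stalk of $T_\lambda P(\kappa)$ at $\mathcal E$ is the cohomology of the affine Grassmannian with coefficients in $\mathcal S_\lambda\otimes P(\kappa)$. There is a natural map $\kappa_{\rho'}\to P(\kappa)$ over $D_{\lambda,\rho}$. Extension by zero from $D_{\lambda,\rho}$, followed by adjunction, gives
$$i_\lambda:P(t_\lambda\kappa)\longrightarrow T_\lambda P(\kappa).$$
These maps commute with $W_F$ by construction. For a word $A=(\lambda_1,\dots,\lambda_k)$, let $i_A$ be their composite.

**Proposition 6.1.** *For each pair as in §5.2 there is a non-zero $\widehat G$-map $m_{\lambda,\mu}:V_\lambda\otimes V_\mu\to V_\nu$ with*
$$m_{\lambda,\mu}\circ i_{(\lambda,\mu)}=i_\nu\circ P(f_{\lambda,\mu}).\tag{5}$$
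*For Cartan and wall pairs, $m_{\lambda,\mu}$ depends only on the $\Omega$-orbit of the pair, and is compatible with pinned automorphisms. If the letters of $A$ lie in one closed chamber and their sum lies in $\Sigma$, then $i_A$ factors through the Cartan component of $\bigotimes V_{\lambda_i}$. Finally, every $i_\lambda$ is split injective on simple objects.*

*Proof.* Let $O$ be the $G(B^+_{\rm dR})$-orbit of $([\lambda],[\nu])$ in $\mathrm{Gr}^\lambda\tilde\times\mathrm{Gr}^\mu$. It has codimension $c$. The map $O\to\mathrm{Gr}^\nu$ is an isomorphism for a Cartan pair, and a $\mathbf P^1$-bundle for a wall pair. For an opposite pair, $O$ is the whole fibre over $[0]$. In each case $O$ is closed in the preimage of $\mathrm{Gr}^\nu$.

Let $\mathcal K$ be the $!$-pushforward of $\mathbb D[-d_\lambda-d_\mu]$ from $\mathrm{Gr}^\lambda\tilde\times\mathrm{Gr}^\mu$, suitably twisted. It lies in ${}^pD^{\le0}$, and ${}^pH^0\mathcal K=\mathcal S_\lambda*\mathcal S_\mu$. Restriction to $O$, followed by the trace, gives a non-zero map from $\mathcal K$ to the $*$-extension of $\mathcal S_\nu|_{\mathrm{Gr}^\nu}$. This extension lies in ${}^pD^{\ge0}$. Taking ${}^pH^0$ defines $m_{\lambda,\mu}$. The stated invariance is clear from the construction.

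By §5.2, the image of $Y$ avoids the boundary of $\overline{\mathrm{Gr}^\nu}$, and $Y$ meets the preimage of $\mathrm{Gr}^\nu$ in $Z=Y\cap O$. Away from that boundary, $m_{\lambda,\mu}$ is restriction and trace. This proves (5).

For a Cartan pair, $Y$ lies in the open subset $O\cong\mathrm{Gr}^\nu$. Extension by zero from $O$ gives a map $\mathcal S_\nu\to\mathcal S_\lambda*\mathcal S_\mu$, and $i_{(\lambda,\mu)}$ is its composite with $i_\nu\circ P(f_{\lambda,\mu})$. Induction gives the claim about $i_A$.

The last claim follows from (5) for opposite pairs and from Propositions 5.1 and 5.2. ∎

We now use the spectral action of $\mathrm{Perf}(Z^1(W_F,\widehat G)/\widehat G)$, which extends the Hecke action for large $\ell$ [FS, X.0.1]. Let $\mathrm{Par}_\theta$ be the open and closed substack where the restriction to $P_F$ is conjugate to $\varphi_\theta|_{P_F}$. From now on, replace $P(\kappa)$ by its direct summand over $\mathrm{Par}_\theta$. Proposition 6.1 remains true.

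By (2), $\mathrm{Par}_\theta=\big(Z^1(W_F/P_F,\widehat T)\cdot\varphi_\theta\big)/\widehat T$. On this stack, the bundle $V_\lambda$ is the direct sum of its weight bundles $V_\lambda[\mu]$, and $P_F$ acts on $V_\lambda[\mu]$ by $\theta^\mu$. Put $\mathcal L_\lambda=V_\lambda[\lambda]$. The universal parameter gives isomorphisms of line bundles $\gamma:\mathcal L_\lambda\to\mathcal L_{\gamma\lambda}$.

## 7. Proof of Theorem D

We first arrange that the fundamental coweights have lifts $\lambda_\alpha\in X_*(T)$, $\alpha\in\Delta$, which are permuted by the pinned Galois action. To do so, enlarge $X_*(T)$ to
$$\Big\{(\lambda,y)\in X_*(T)_{\mathbf Q}\times\mathbf Z^\Delta:\ \lambda-\sum y_\alpha\bar\lambda_\alpha\in X_*(T)\Big\},$$
where $\bar\lambda_\alpha$ is the fundamental coweight in the rational span of the coroots. This embeds $G$ in a tame group with the same derived group. Extend $\theta$ to its maximal torus. The theorem for the larger group implies it for $G$.

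Take $S=T$ and $n=2h$, so that $10L=40h+50$. Let $\delta$ be as in (3). Since $\delta$ has finite order, it suffices to show that it is trivial modulo one large $\ell$.

Reduce $\pi_\theta$ modulo $\ell$, and take an irreducible subquotient containing $\kappa_\theta$. It is a quotient of $P(\kappa_\theta)$, with parameter $\delta\varphi_\theta$. We use primes for the objects attached to $G'$ and a companion $\theta'$. By Lemma 3.2(b), $P'(\kappa_{\theta'})$ likewise has an irreducible quotient with parameter $\varphi_{\theta'}$.

By Proposition 5.2, the groups $G$ and $G'$ have the same functors $t_\lambda$, the same Galois isomorphisms, and the same Cartan and wall fusions. Let $\mathcal C$ be the groupoid of simple objects obtained from $\kappa_\theta$ by applying the $t_\lambda$. For $\kappa\in\mathcal C$, both $P(\kappa)$ and $P'(\kappa)$ are non-zero. This follows by induction, because $P(\kappa)$ is a summand of $T_{-\lambda}P(t_\lambda\kappa)$.

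### Step 1. The group $G'$

Fix $\kappa\in\mathcal C$ and $\lambda\in\Sigma$. The group $P_F$ acts on $t_\lambda\kappa$ by a character $\vartheta$, which does not depend on $\theta'$. The weights of $V'_\lambda$ have the form $\lambda+\mu$, with $\mu$ in a fixed finite subset $\Xi$ of $X_*(T_{H'})$. Since $i'_\lambda$ is split injective, $\vartheta=\theta^\lambda\theta'^\mu$ for some $\mu\in\Xi$. By Lemma 3.2(a), we can choose $\theta'$ so that this fails for every $\mu\neq0$. Hence
$$P_F\text{ acts on }t_\lambda\kappa\text{ by }\theta^\lambda.\tag{6}$$

Now fix a companion with $\theta'^\mu\ne1$ for all non-zero $\mu\in\Xi$. By (6), $i'_\lambda$ lands in $\mathcal L'_\lambda*P'(\kappa)$. Equation (5) for opposite pairs shows that it is split surjective onto this summand. So
$$i'_\lambda:P'(t_\lambda\kappa)\xrightarrow{\ \sim\ }\mathcal L_\lambda'*P'(\kappa).$$

For a Cartan or wall pair, the Clebsch–Gordan rule shows that $m'_{\lambda,\mu}$ is, up to a scalar, a tensor product of Cartan projections and at most one determinant pairing. It therefore maps $\mathcal L'_\lambda\otimes\mathcal L'_\mu$ isomorphically onto $\mathcal L'_{\lambda+\mu}$. By (5), $f_{\lambda,\mu}$ is non-zero on $\mathcal C$. Hence it is an isomorphism.

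### Step 2. The group $G$

We claim that likewise
$$i_\lambda:P(t_\lambda\kappa)\xrightarrow{\ \sim\ }\mathcal L_\lambda*P(\kappa).\tag{7}$$
Wild inertia need not separate the weights of $V_\lambda$, so (6) alone is not enough.

Fix a chamber, and let $A=(\lambda_1,\dots,\lambda_k)$ list each of its fundamental coweights twice, in any order. Choose an $\Omega$-invariant positive definite form $(\,,)$ on the rational span of the coroots, extended by zero on the centre. Let $\mathrm{Cas}_{ij}$ be the corresponding Casimir tensor of $\widehat G$, acting on the factors $i\ne j$ of $\bigotimes V_{\lambda_i}$. On the Cartan component it is the scalar $(\lambda_i,\lambda_j)$.

The map $i_A$ lands in the Cartan component, by Proposition 6.1. By (6), it also lands in the summand $U$ on which $P_F^k$ acts by $(\theta^{\lambda_i})_i$. The root terms of $\mathrm{Cas}_{ij}$ carry $U$ into other eigenspaces, because $\theta^{\beta^\vee}\ne1$. The remaining term acts on the weights $(\mu_1,\dots,\mu_k)$ by $(\mu_i,\mu_j)$.

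Project to $U$. As $\ell$ is large, we find that the component of $i_A$ in the weights $(\mu_i)$ vanishes unless
$$(\mu_i,\mu_j)=(\lambda_i,\lambda_j)\ \text{ for all } i\ne j,\qquad\theta^{\mu_i}=\theta^{\lambda_i}\ \text{ for all }i .$$

Suppose these conditions hold. Each letter occurs twice, so the Cauchy–Schwarz inequality gives $|\mu_i|=|\lambda_i|$. Then $|\sum\mu_i|=|\sum\lambda_i|$, so $\sum\mu_i$ is an extremal weight of the tensor product. Hence there is a single $\sigma\in\Omega$ with $\mu_i=\sigma\lambda_i$ for all $i$. The $\lambda_i$ generate $X_*(T)$ modulo the centre, so $\sigma$ centralizes $\varphi_\theta(P_F)$. By (2), $\sigma=1$.

Now $i_A$ is $i_{\lambda_1}$ followed by a split injection that preserves the weights of the first factor. So $i_{\lambda_1}$ lands in $\mathcal L_{\lambda_1}*P$. This holds on all of $\mathcal C$, because the $t_{\lambda_i}$ are equivalences. The same is trivially true for central $\lambda$. It then follows for all $\lambda\in\Sigma$ from (5) for Cartan pairs. As in Step 1, opposite pairs now give (7).

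### Step 3. Loops

Consider words in letters $[\lambda]^{\pm1}$, with $\lambda\in\Sigma$. Allow the following moves and their inverses:

1. replace a letter $[\lambda]$ by $[\gamma\lambda]$, for $\gamma\in W_F$;
2. replace $[\lambda][\mu]$ by $[\lambda+\mu]$, for a Cartan pair, or for a wall pair in the $\Omega$-orbit of some $(\lambda_\alpha,s_\alpha\lambda_\alpha)$;
3. cancel adjacent inverse letters.

Each move is an isomorphism between composites of the functors $t_\lambda^{\pm1}$. A loop of moves therefore acts, on the object obtained from $\kappa_\theta$, by a scalar.

Each move is also an isomorphism between tensor products of the line bundles $\mathcal L_\lambda^{\pm1}$. So the loop defines a function on $\mathrm{Par}_\theta$. By (5) and (7), this function acts on $P(\kappa_\theta)$ by the scalar just found. On an irreducible quotient of $P(\kappa_\theta)$, it acts by its value at the Fargues–Scholze parameter.

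The same holds for $G'$, with the same scalar. We conclude:

$(*)$ *Every loop has the same value on the lines $V_\lambda[\lambda]$ with the parameter $\delta\varphi_\theta$ as on the lines $V'_\lambda[\lambda]$ with the parameter $\varphi_{\theta'}$.*

### Step 4. Comparing the lines

For dominant $\lambda$, let $e_\lambda\in V_\lambda$ be the highest weight vector given by the class of a point in top cohomology. Pinned automorphisms, including the action of $W_F$, permute these vectors [FS, VI.11]. Put $e_{\sigma\lambda}=n(\sigma)e_\lambda$ for $\sigma\in\Omega$.

For every automorphism $\sigma$ of the root datum and every $\lambda$, we have
$$n(\sigma)e_\lambda=\Big(\prod_{\beta>0,\ \sigma\beta<0,\ \langle\beta,\lambda\rangle<0}(-1)^{\langle\beta,\lambda\rangle}\Big)e_{\sigma\lambda}.\tag{8}$$
For a simple reflection, this holds because $n(s_\alpha)^2$ acts on $e_\lambda$ by $(-1)^{\langle\alpha,\lambda\rangle}$. The general case follows by induction along a reduced word.

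Define $e'_\lambda$ in the same way for $G'$, using the same positive roots. The group generated by $\Omega$ and the Galois group acts on the root datum of $G'$, through its actions on $X_*(S)$ and on $\Phi$. Formula (8) gives the same signs for $G'$ as for $G$.

We now compare each move for $G$ with the same move for $G'$, in these bases.

*Galois moves.* By (1) and (8), $\varphi_\theta(\gamma)$ and $\varphi_{\theta'}(\gamma)$ act by the same scalars. So the ratio for such a move is $(\gamma\lambda)(\delta(\gamma))$.

*Cartan moves.* By (8) and the invariance in Proposition 6.1, the ratio for a fusion move is invariant under $\Omega$ and the Galois group. For a dominant Cartan pair, both $m$ and $m'$ send the product of the point classes to the point class. Any Koszul sign depends only on $d_\lambda$ and $d_\mu$, which are the same for both groups. So Cartan moves have ratio $1$.

*Wall moves.* The ratio is a constant $k_\alpha$, which depends only on the pinned Galois orbit of $\alpha$. Choose $t\in\widehat T(\Lambda)$, fixed by the pinned action, with $\alpha^\vee(t)=k_\alpha^{-1}$ for all $\alpha\in\Delta$. Multiply each $e_\lambda$ by $\lambda^+(t)$, where $\lambda^+$ is the dominant conjugate of $\lambda$. This leaves the Galois and Cartan ratios unchanged. Since $\lambda_\alpha+s_\alpha\lambda_\alpha=2\lambda_\alpha-\alpha^\vee$ is dominant, it multiplies $k_\alpha$ by $\alpha^\vee(t)$.

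So we may assume that all moves of types 2 and 3 have ratio $1$.

### Step 5. Conclusion

The group with generators $[\lambda]$ and the relations of type 2 is $X_*(T)$. Indeed, the Cartan relations express each letter through central letters and the fundamental coweights of its chamber, and these commute. A wall relation expresses the one new fundamental coweight of an adjacent chamber through the letters of the old chamber. So the group is generated by the central letters and the commuting $[\lambda_\alpha]$, and it maps isomorphically onto $X_*(T)$.

Suppose that $\sum_i(\gamma_i\lambda_i-\lambda_i)=0$, with $\lambda_i\in\Sigma$ and $\gamma_i\in W_F$. Apply $\gamma_i$ to the $i$-th letter of $[\lambda_1]\cdots[\lambda_k]$, and return to this word by moves of types 2 and 3. By $(*)$ and Step 4,
$$\prod_i(\gamma_i\lambda_i)(\delta(\gamma_i))=1 .$$
Thus $\gamma\lambda-\lambda\mapsto(\gamma\lambda)(\delta(\gamma))$ defines a homomorphism from a subgroup of $X_*(T)$ to $\Lambda^\times$. Extend it to an element $t\in\widehat T(\Lambda)$. Then $\delta(\gamma)=t\,\gamma(t)^{-1}$ for all $\gamma$.

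So $\delta$ is trivial modulo $\ell$, and therefore trivial. This proves Theorem D, and with it Theorem A. ∎
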